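\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathsf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ud}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Singular points of generic stopping boundaries]{Generic optimal stopping boundaries with finite-time horizon have finitely many singular points}
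\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study optimal stopping with finite-time horizon for a time-homogeneous diffusion in $\R^n$, in a region where the data are smooth, the noise is non-degenerate and waiting is costly. For $n\ge2$ the optimal boundary may have continua of singular points. We prove that this is exceptional in every dimension. For an open and dense set of gain functions, which also has full measure, a given compact set contains only finitely many singular points and all of them are non-degenerate. No convexity or monotonicity in the state variable is assumed. The same conclusion holds for the classical one-phase Stefan problem with a generic boundary temperature.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we study the geometry of the stopping set for a diffusion in $\R^n$ on a finite-time horizon. When the dynamics, the discount rate and the gain function do not depend on time, that set has the form $\{t\ge c(x)\}$. For $n=1$, De Angelis \cite{DeA} used this parametrisation to prove, under local assumptions, that $c$ is continuous and changes monotonicity at most once on any interval where waiting is costly. The boundary then consists of monotone arcs which meet at isolated points. We ask how much of this picture survives for $n\ge2$.

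A boundary point is \emph{regular} if $c$ is smooth with non-zero gradient near it, and \emph{singular} otherwise. Singular points cannot be avoided, because they appear whenever the time sections of the stopping set change topology. They need not be isolated either: in a rotationally symmetric problem they fill circles or spheres. Our main result (Theorem \ref{thm:main}) says that in every dimension a generic gain function produces only \emph{finitely many} singular points in a given compact set. Here generic means open and dense, and also of full measure. The theorem covers the one-phase Stefan problem too, with the boundary temperature in place of the gain function.

In the optimal stopping literature, regularity of multi-dimensional boundaries is usually derived from structural conditions, such as convexity or monotonicity, which exclude singular points from the outset (see, e.g., \cite{DS,LS}). Without such conditions, most of what is known concerns the Stefan problem. Caffarelli \cite{C77} and Kinderlehrer and Nirenberg \cite{KN} proved the dichotomy between regular and singular points. Figalli, Ros-Oton and Serra \cite{FRS} showed that the singular set has parabolic dimension at most $n-1$ and that, for $n\le3$, almost every time is free of singular points. The first statement was extended to general obstacles by Mart\'inez and Ros-Oton \cite{MR}, and the second one to $n=4$ by Colombo \cite{Co}. These results apply to every solution, so they must allow singular sets of dimension $n-1$. We are not aware of an earlier generic finiteness theorem for any $n\ge2$.

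Two other lines of work are close in spirit. Schaeffer \cite{Sch} conjectured that free boundaries in the elliptic obstacle problem are generically smooth (see \cite{Mo,FRS0}). Our theorem is the counterpart of that statement for the evolution problem, where finiteness is the most one can expect. For mean curvature flow, generic non-degeneracy and finiteness of singularities are studied in \cite{SX,DHS}, and we share with those works the general plan of perturbing degenerate singularities away.

The proof is a transversality argument for an equation which does not depend smoothly on its data. We show that being singular imposes $n+1$ linear conditions on first variations of the solution, that perturbations of the data meet these conditions transversally, and that non-degenerate singular points are isolated. The first step uses a three-scale inequality of the type introduced by Simon \cite{Si}. Points where two fronts collide need a finer expansion (Proposition \ref{prop:exp}). For the heat operator with constant cost that expansion is due to \cite{FRS} at most points and to \cite{Co} at all points. We need variable data, so we give a proof. Its first step adapts an observation of Franceschini and Savin \cite{FS}, and its second step plays the role of the epiperimetric inequalities in \cite{CV,Co}.

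Section \ref{sec:set} contains the setting and the main theorem. Blow-ups at singular points are studied in Section \ref{sec:blow} and colliding fronts in Section \ref{sec:one}. Section \ref{sec:nd} deals with non-degenerate points, and Section \ref{sec:gen} shows that they are the only ones for generic data. An appendix explains why the classical regularity theory applies to our operators.

\section{Setting}\label{sec:set}

\subsection{The underlying process and the gain function}
Let $X$ solve $\ud X_t=b(X_t)\ud t+\sigma(X_t)\ud W_t$ in $\R^n$, with Lipschitz coefficients. Let $r\ge0$ be continuous and let $g$ be continuous with polynomial growth. The value function
\[
v(t,x)=\sup_{0\le\tau\le T-t}\E_x\big[D_\tau g(X_\tau)\big],\qquad D_t=e^{-\int_0^tr(X_s)\ud s},
\]
is continuous and non-increasing in $t$. We set $c(x)=\inf\{t\ge0:v(t,x)=g(x)\}$, $a=\frac12\sigma\sigma^\top$, $\cL=a:D^2+b\cdot\nabla-r$ and $P=\partial_t-\cL$. Our only further assumption is local.

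\begin{assumption}\label{ass}
The set $\cO\subset\R^n$ is open and bounded. In a neighbourhood of $\overline\cO$ the functions $a,b,r,g$ are $C^\infty$, the matrix $a$ is positive definite and $f:=-\cL g>0$.
\end{assumption}

From now on $t$ denotes time to maturity and $u(x,t)=v(T-t,x)-g(x)$. It is standard (see \cite{BL}) that $u\in W^{2,1}_{p,loc}(\cO\times(0,T))$ for all $p<\infty$ and
\begin{equation}\label{eq:obs}
Pu=-f\ind_{\{u>0\}},\qquad u\ge0,\qquad\partial_tu\ge0\qquad\text{in }\cO\times(0,T).
\end{equation}
Moreover $\partial_tu>0$ wherever $u>0$. Otherwise the strong maximum principle would make $u(x,\cdot)$ a positive constant on some $(0,t]$, whereas $u(x,0)=0$.

Let $\cF$ be the Fr\'echet space of smooth functions which vanish outside $\cO$, and let $\cF_0$ be the open subset where $\cL(g+\phi)<0$ on $\overline\cO$. For $\phi\in\cF_0$ we denote by $u^\phi$ the function $u$ associated with the gain $g+\phi$.

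\subsection{The Stefan problem}\label{sec:stefan}
Let $\cD$ be a smooth bounded domain and let the initial ice $I\subset\cD$ be compact, with $\R^n\setminus I$ connected. Let $\theta_0$ be a bounded, continuous, positive temperature on $\cD\setminus I$ and let $\phi>0$ be the temperature on $\partial\cD$. The time integral of the temperature in the one-phase Stefan problem solves an obstacle problem (see \cite{Fr}). With $X=x+\sqrt2W$ and $\tau_\cD$ its exit time from $\cD$, that integral equals
\[
u^\phi(x,t)=\sup_{\tau\le t\wedge\tau_\cD}\E_x\Big[\int_0^\tau(\theta_0\ind_{\cD\setminus I}-\ind_I)(X_s)\ud s+\ind_{\{\tau=\tau_\cD\}}\int_0^{t-\tau}\phi(X_\tau,s)\ud s\Big].
\]
It satisfies \eqref{eq:obs} with $\cO=\mathrm{int}(I)$, $\cL=\Delta$ and $f=1$, and again $\partial_tu>0$ wherever $u>0$. In this setting $\cF=C^\infty(\partial\cD\times[0,T])$ and $\cF_0$ is the set of its positive elements.

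In both settings $\phi\mapsto u^\phi(x,t)$ is convex and Lipschitz for the supremum norm.

\subsection{Regular and singular points}
We write $Y=(x,t)$, $x=(x',x_n)$, $\|Y\|=|x|\vee|t|^{1/2}$, $Q_s=B_s\times(-s^2,0]$, $Q_s(Z)=Z+Q_s$ and $\|h\|_s=\sup_{Q_s}|h|$. We let $\Omega=\{u>0\}$, $\Lambda=\{u=0\}$ and $\Gamma=\partial\Omega$. The time sections $\Lambda_t$ decrease with $t$. To \emph{normalise} at $Z$ means to translate, change $x$ linearly and multiply $u$ by a constant, so that $Z=0$, $a(0)=I$ and $f(0)=1$. In those coordinates we put $u_{Z,s}(x,t)=s^{-2}u(sx,s^2t)$.

We use standard linear parabolic estimates freely (see \cite{Li}), in particular the local maximum principle
\begin{equation}\label{eq:lmp}
h\ge0\ \text{ and }\ Ph\le\delta\ \text{ in }Q_{2s}\quad\Longrightarrow\quad\|h\|_s\le C\fint_{Q_{2s}}h+C\delta s^2.
\end{equation}
The following facts are classical (see the Appendix). They hold uniformly on compact subsets of $\cO\times(0,T)$ and for $\phi$ near a given element of $\cF_0$.
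\begin{itemize}
\item[(F1)] $\partial_tu$ and $D^2u$ are bounded, $\partial_tu$ is continuous and vanishes on $\Lambda$, and $\sup_{Q_s(Z)}u\ge cs^2$ for $Z\in\overline\Omega$.
\item[(F2)] If $Z_j\in\Gamma$ and $s_j\to0$, a subsequence of $u_{Z_j,s_j}$ converges locally uniformly to a time-independent convex solution $U$ of $\Delta U=\ind_{\{U>0\}}$. Either $U$ belongs to $\cP=\{\frac12x\cdot Ax:A\ge0,\ \mathrm{tr}A=1\}$, or the blow-up of $U$ at $0$ is a half-space solution $\frac12(x\cdot e)_+^2$.
\item[(F3)] There is $\eps_0>0$ with the following property. Let $u$ solve \eqref{eq:obs} in $Q_s(Z)$ with $s\le\eps_0$, and let $\|u_{Z,s}-\frac12(x_n)_+^2\|_1\le\eps_0$. Then $\{u_{Z,s}>0\}=\{x_n>\gamma(x',t)\}$ in $Q_{1/2}$. Each derivative of $\gamma$, and of $u_{Z,s}$ on that set, is bounded by a constant depending only on its order and on the data.
\end{itemize}

If a blow-up of $u$ at $Z\in\Gamma$ is a half-space solution, then $\Gamma$ is smooth near $Z$, by (F3) applied at a slightly later time. Hopf's lemma for $\partial_tu$ shows that it moves with non-zero speed. Thus $\Gamma$ is locally the graph of the smooth function $T-c$, with $\nabla c\ne0$, and $Z$ is regular. At the remaining points all blow-ups belong to $\cP$, so $\Lambda_t$ has zero density there. These are the singular points and we denote their set by $\Sigma$. By (F2), (F3) and compactness, limits of singular points are singular, also when $\phi$ varies, and
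\begin{equation}\label{eq:unif}
\mathrm{dist}_{L^\infty(Q_1)}(u_{Z,s},\cP)\to0\quad\text{as }s\to0,\text{ uniformly for }Z\in\Sigma.
\end{equation}

We can now state the main result. Non-degeneracy is introduced in Definition \ref{def:nd}.

\begin{theorem}\label{thm:main}
Consider either the stopping problem under Assumption \ref{ass} or the Stefan problem of Section \ref{sec:stefan}, in any dimension. Let $K\subset\cO\times(0,T)$ be compact and let $\cG_K$ be the set of $\phi\in\cF_0$ for which every singular point of $u^\phi$ in $K$ is non-degenerate. Then:
\begin{itemize}
\item[(i)] For $\phi\in\cG_K$ the function $u^\phi$ has finitely many singular points in $K$.
\item[(ii)] $\cG_K$ is open and dense in $\cF_0$.
\item[(iii)] Let $(\phi_j)_{j\ge1}$ span a dense subspace of $\cF$, with $\sum_j\|\phi_j\|_{C^k}<\infty$ for all $k$. Let $(\lambda_j)_{j\ge1}$ be independent and uniform on $[-1,1]$. For every $\phi_0\in\cF$, the function $\phi_0+\sum_j\lambda_j\phi_j$ lies in $\cF_0\setminus\cG_K$ with probability zero.
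\end{itemize}
In particular, the singular set is locally finite in $\cO\times(0,T)$ for a residual set of $\phi\in\cF_0$.
\end{theorem}

\begin{example}[Genericity is needed and finiteness is optimal]
In a rotationally symmetric Stefan problem in $\R^3$, a ring of ice which melts completely has a circle of singular points. On the other hand, for any data the last point of ice to melt is singular. So the singular set cannot be removed by a perturbation.
\end{example}

\begin{example}[Basket options]
Let $g(x)=(k-\sum_ix_i)^+$ with $k>0$, let $r>0$ be constant and $b(x)=rx$. Then $\cL g=-rk$ in the money. Assumption \ref{ass} holds in every open set compactly contained in that region on which the local volatility is smooth and non-degenerate. In such models the value function need not be convex.
\end{example}

\subsection{Regularity in the sense of diffusions and first variations}
We recall a device which goes back to Caffarelli.

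\begin{lemma}\label{lem:pos}
There is $c_0>0$ such that the following holds. If $z\in C(\overline{Q_s})$ vanishes on $\Lambda$, $Pz\ge f/2$ in $\Omega\cap Q_s$ and $z\ge-c_0s^2$, then $z\ge0$ in $Q_{s/2}$.
\end{lemma}
\begin{proof}
For $(y,\tau)\in\Omega\cap Q_{s/2}$, apply the minimum principle to $z+4c_0(|x-y|^2+\tau-t)$ in $\Omega\cap Q_{s/2}(y,\tau)$.
\end{proof}

Let $\tau_*$ be the first entry time of $(X_s,t-s)$ into $\Lambda$. Since $\partial_tu>0$ in $\Omega$, the lemma applies near any point of $\Gamma$ to $z=C\partial_tu-u$ with $C$ large. We have $Pz=f$ and $z\ge0$. By Dynkin's formula, $\tau_*\to0$ in probability as the starting point approaches $\Gamma$. For $\phi\in\cF$ we define, in the two settings respectively,
\[
h_\phi=\E_x[D_{\tau_*}\phi(X_{\tau_*})]-\phi(x),\qquad h_\phi=\E_x\Big[\ind_{\{\tau_\cD\le\tau_*\}}\int_0^{t-\tau_\cD}\phi(X_{\tau_\cD},s)\ud s\Big].
\]
Then $h_\phi$ is continuous in $\cO\times(0,T)$ and vanishes on $\Lambda$. In $\Omega$ it solves $Ph_\phi=\cL\phi$, respectively $Ph_\phi=0$.

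Given $\phi_0,\dots,\phi_N\in\cF$, we write $u^\lambda$ for the solution associated with $\phi_0+\sum_{j\le N}\lambda_j\phi_j\in\cF_0$. We write $h_\mu$ for its variation in the direction $\sum_{j\le N}\mu_j\phi_j$.

\begin{lemma}\label{lem:diff}
For almost every $\lambda$ we have $u^{\lambda+\mu}=u^\lambda+h_\mu+o(|\mu|)$, locally uniformly in $\{u^\lambda>0\}\cap(\cO\times(0,T))$.
\end{lemma}
\begin{proof}
By convexity, for almost every $\lambda$ the map $\lambda\mapsto u^\lambda(Y)$ is differentiable for all $Y$ in a countable dense set. Using $\tau_*$ as a suboptimal rule gives $u^{\lambda+\mu}\ge u^\lambda+h_\mu$, which identifies the derivative. The difference quotients are bounded, hence locally equicontinuous in $\{u^\lambda>0\}$ by interior estimates.
\end{proof}

\section{Blow-ups at singular points}\label{sec:blow}

Normalise at $Z\in\Sigma$. Let $G(x,s)$ be the heat kernel and let $\zeta(x,t)=\zeta_1(x)\zeta_2(t)$ be a cut-off equal to $1$ near the origin. For small $s$ put $m(s)=\int_{\Lambda_{-s}}\zeta G(x,s)\ud x$. Since $\Lambda_{-s}\subset\Lambda_{-2s}$, for all $R\ge0$ we have
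\begin{equation}\label{eq:tail}
\int_{\Lambda_{-s}\setminus B_{R\sqrt s}}\zeta\,(1+|x|^4s^{-2})\,G(x,s)\ud x\le Ce^{-R^2/16}m(2s).
\end{equation}
For the heat operator, uniqueness and continuity of blow-ups are known \cite{Bl,LM}. The next proof also covers variable coefficients.

\begin{lemma}\label{lem:blow}
As $s\to0$, $u_{Z,s}$ converges to some $p_Z\in\cP$, uniformly for $Z\in\Sigma$ in compact sets and locally uniformly in $\phi$. In particular $p_Z$ is continuous in $(Z,\phi)$. Moreover $\int_0m(s)\,\ud s/s<\infty$.
\end{lemma}
\begin{proof}
We have $(\partial_t-\Delta)(\zeta u)=\zeta\ind_\Lambda-1+O(\|Y\|)$. Hence $A(s)=\int(\zeta u)(x,-s)D^2G(x,s)\ud x$ satisfies
\[
sA'(s)=\int_{\Lambda_{-s}}\zeta\Big(\frac I2-\frac{x\otimes x}{4s}\Big)G(x,s)\ud x+O(\sqrt s).
\]
Below, $o(1)$ is uniform as $s\to0$. By \eqref{eq:unif} and (F2), $A(s)$ is within $o(1)$ of a non-negative matrix of trace one, and $u_{Z,\sqrt s}-\frac12x\cdot A(s)x\to0$ locally uniformly. So $|A(s)x|=o(\sqrt s)$ on $\Lambda_{-s}\cap B_{R\sqrt s}$ for each $R$. Together with \eqref{eq:tail} this gives
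\[
s(A^2)'(s)=m(s)A(s)+o(1)\,m(2s)+O(\sqrt s).
\]
Taking traces and integrating shows that $\int_0m(s)\ud s/s\le C$. Integrating the matrix identity then gives $A(s_1)^2\le A(s_2)^2+o(1)I$ for $s_1<s_2\to0$. Non-negative matrices with $A_1^2\le A_2^2$ satisfy $A_1\le A_2$, so they coincide if their traces do. By compactness, $A(s_1)-A(s_2)=o(1)$.
\end{proof}

The \emph{rank} of $Z$ is the rank of $D^2p_Z$. We write $L=\{p_Z=0\}$. For every $\eta>0$ and all small $s$, the set $\Lambda\cap Q_s$ lies within distance $\eta s$ of $L\times\R$.

\section{Colliding fronts}\label{sec:one}

In this section $0$ is a normalised singular point of rank one, with blow-up $\frac12x_n^2$. Constants may depend on this point. The map $l\mapsto\Delta(x_n^2l)$ is a bijection of the linear functions. So there is a linear $l_0$ such that $p=\frac12x_n^2(1+l_0(x))$ satisfies $\cL p=f+O(|x|^2)$. Near the origin, $w=u-p$ is non-positive on $\Lambda$ and non-negative on the plane $L=\{x_n=0\}$, and
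\begin{equation}\label{eq:w}
Pw=f\ind_\Lambda+O(|x|^2),\qquad Pw^\pm\le C|x|^2.
\end{equation}
We write $w_s(x,t)=s^{-3}w(sx,s^2t)$.

\begin{proposition}\label{prop:exp}
There is $\beta>0$ such that $|w-q|\le C\|Y\|^{3+\beta}$ for $t\le0$ near the origin, where
\[
q=x_nS(x',t)+\tfrac12|x_n|J(x',t)+k_\pm x_n^3\quad\text{for }\pm x_n\ge0
\]
is caloric off $L$ and $\partial_tq\ge c|x_n|$. Here $S$ and $J$ are parabolically homogeneous quadratic polynomials, and $J=\alpha t-x'\cdot Bx'$ with $\alpha>0$ and $B\ge0$.
\end{proposition}
\begin{proof}
Let $U=\zeta w$ and $F=(\partial_t-\Delta)U=\zeta\ind_\Lambda+O(\|Y\|)$.

\textbf{Step 1.} (\emph{Almost cubic decay}). We claim that for every $\eps>0$
\begin{equation}\label{eq:3-}
\|w\|_s\le C_\eps s^{3-\eps},\qquad|x_n|\le C_\eps s^{2-\eps}\ \text{ on }\Lambda\cap Q_s.
\end{equation}
Write $G=G'(x',s)G_1(x_n,s)$, with $G_1=0$ at non-positive times. Since $U=o(\|Y\|^2)$, the integrals of $F(y,-\tau)$ against $G(y,\tau)$ and against $\partial_{nn}G(y,\tau)$ vanish. They converge absolutely by Lemma \ref{lem:blow} and \eqref{eq:tail}. Combining them with Duhamel's formula we get
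\begin{equation}\label{eq:mel}
0\le\int U(x',0,-s)G'(x',s)\ud x'=\iint F(y,-\tau)G(y,\tau)\,k\Big(\frac{y_n}{\sqrt\tau},\frac s\tau\Big)\ud y\,\ud\tau,
\end{equation}
where $k(z,\vartheta)=G_1(z,1-\vartheta)/G_1(z,1)-1-\vartheta(\frac12-\frac{z^2}4)$.

Fix $\mu\in(2,\frac52)$. Set $k_\mu(z,d)=\int_d^\infty\vartheta^{-\mu}k(z,\vartheta)\ud\vartheta$ and $\chi(d)=1\wedge d^{2-\mu}$. We have $|k|\le C(1+z^4)\vartheta^2(1-\vartheta)^{-1/2}$ for $\vartheta<1$, so $|k_\mu|\le C(1+z^4)\chi(d)$. The function $k(0,\cdot)$ is positive on $(0,1)$ and negative on $(1,\infty)$. Analytic continuation of the Beta integral gives, in terms of Euler's Gamma function,
\[
k_\mu(0,0)=\frac{\Gamma(1-\mu)\Gamma(1/2)}{\Gamma(3/2-\mu)}<0.
\]
Hence there is $z_0>0$ such that $k_\mu(z,d)\le-c\chi(d)$ for $|z|\le z_0$ and all $d$.

Multiply \eqref{eq:mel} by $s^{-\mu}$ and integrate over $s>s_1$. This replaces $k$ by $\tau^{1-\mu}k_\mu(y_n/\sqrt\tau,s_1/\tau)$. The term $O(\|Y\|)$ in $F$ contributes at most a constant, because $\mu<\frac52$. For any $R$ and small $\tau$ we have $|y_n|\le z_0\sqrt\tau$ on $\Lambda_{-\tau}\cap B_{R\sqrt\tau}$. By \eqref{eq:tail}, for some $\tau_R>0$,
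\[
\int_0^{\tau_R}\big(c\,m(\tau)-Ce^{-R^2/16}m(2\tau)\big)\tau^{1-\mu}\chi(s_1/\tau)\ud\tau\le C_R.
\]
Both parts of this integral are finite by Lemma \ref{lem:blow}. We take $R$ large, absorb the second part and let $s_1\to0$. Thus $\int_0m(\tau)\tau^{1-\mu}\ud\tau<\infty$ for all $\mu<\frac52$. As the sections of $\Lambda$ are monotone, $\fint_{Q_s}|F|\le C_\eps s^{1-\eps}$.

Subtract from the kernel in Duhamel's formula its parabolic Taylor polynomial of degree two, and sum over dyadic cylinders. This shows that $U$ is within $Cs^{3-\eps}$ of a fixed polynomial of parabolic degree at most two, in the mean over $Q_s$. The polynomial is zero because $U=o(\|Y\|^2)$. Now \eqref{eq:w} and \eqref{eq:lmp} give the first claim in \eqref{eq:3-}. Since $w^-$ vanishes on $L$, the boundary Lipschitz estimate gives $w^-\le Cs^{2-\eps}|x_n|$ in $Q_s$. On $\Lambda$ we have $w^-=p\ge x_n^2/4$, and the second claim follows.

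\textbf{Step 2.} (\emph{Convergence in self-similar variables}). Let $\rho=e^{-\tau/2}$ and $\omega(y,\tau)=\rho^{-3}U(\rho y,-\rho^2)$. We work in $L^2(\nu)$ with $\nu=G(y,1)\ud y$, and we set $\fa(\varphi,\psi)=\int(\nabla\varphi\cdot\nabla\psi-\frac32\varphi\psi)\ud\nu$. Then
\begin{equation}\label{eq:ss}
\langle\dot\omega,\varphi\rangle+\fa(\omega,\varphi)=\langle\fm+\fe,\varphi\rangle,
\end{equation}
where $\fm=\rho^{-1}\zeta f\ind_\Lambda\ge0$ and $\fe=\rho^{-1}F-\fm$, both evaluated at $(\rho y,-\rho^2)$.

Where $\zeta=1$ we have $\rho|\fe|\le C(|x||D^2w|+|\nabla w|+|w|+|x|^2)$. In $Q_s$, interpolation gives $|\nabla w|\le Cs^{3/2-\eps}$. Also $D^2w$ is bounded, and interior estimates give $|D^2w|\le Cs^{1/5-\eps}$ where $|x_n|\ge s^{7/5}$. Therefore $\|\fe\|\le C\rho^{1/6}$.

Let $\cV$ be the span of the functions $\ind_{\{\pm y_n>0\}}\pi(y)$, where $\pi$ is a Hermite polynomial of degree at most $3$ which is odd in $y_n$. Almost everywhere on $\Lambda$, $\omega$ and $\dot\omega$ agree with the corresponding expressions for $-p$. So \eqref{eq:3-} yields
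\[
\|\omega\|\le C_\eps\rho^{-\eps},\qquad\langle\fm,|\omega|+|\dot\omega|\rangle\le C\rho^{1/2},\qquad\langle\fm,|\varphi|\rangle\le C\rho^{1/2}\|\varphi\|\quad(\varphi\in\cV).
\]
Put $\delta=\rho^{1/7}$, $H=\|\omega\|^2$ and $\cW=\fa(\omega,\omega)$. Testing \eqref{eq:ss} with $\omega$ and with $\dot\omega$ we get
\begin{equation}\label{eq:HW}
\dot H=-2\cW+O(\delta),\qquad\dot\cW\le-(2-\delta)\|\dot\omega\|^2+C\delta.
\end{equation}

Next we show that
\begin{equation}\label{eq:loj}
\cW\le C\|\dot\omega\|^2+C\delta.
\end{equation}
Let $\mathsf t(\varphi)=\int\varphi(y',0)G((y',0),1)\ud y'$. The space $\cV$ is spanned by the Dirichlet eigenfunctions of the Ornstein--Uhlenbeck operator on the two half-spaces with eigenvalue at most $\frac32$, and the next eigenvalue is $2$. So $\fa\le0$ on $\cV$. By compactness of $H^1(\nu)\subset L^2(\nu)$,
\[
\fa(z,z)\ge\tfrac14\|z\|^2-C\,\mathsf t(|z|)^2\qquad\text{for }z\perp\cV.
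\]
The function $\psi=|y_n|^3-6|y_n|\in\cV$ satisfies $\fa(\varphi,\psi)=12\,\mathsf t(\varphi)$. As $\omega\ge0$ on $L$, testing \eqref{eq:ss} with $\psi$ gives
\begin{equation}\label{eq:tr}
\mathsf t(|\omega|)\le C\|\dot\omega\|+C\delta.
\end{equation}
Write $\omega=\varphi+z$ with $\varphi\in\cV$ and $z\perp\cV$. Then $z=\omega$ on $L$ and
\[
\cW=\fa(\varphi,\varphi)+2\fa(\omega,z)-\fa(z,z)\le2\|\dot\omega\|\|z\|-\tfrac14\|z\|^2+C\|\dot\omega\|^2+C\delta.
\]
This proves \eqref{eq:loj}.

By \eqref{eq:HW}, $\cW+C\delta$ is non-increasing for a large $C$. Suppose that its limit is negative. Then $|\cW|\ge c$ for large $\tau$, and $\|\dot\omega\|^2\ge\dot H^2/(4H)\ge(1-C\delta)\cW^2/H$. It follows from \eqref{eq:HW} that $\frac{\ud}{\ud\tau}(H/|\cW|)\le C\delta(1+H)$, which is integrable. Hence $\dot H\ge cH$, and this contradicts $H\le C_\eps\rho^{-2\eps}$ for small $\eps$. Thus $\cW\ge-C\delta$.

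Now \eqref{eq:HW} and \eqref{eq:loj} give $\dot\cW\le-c\cW+C\delta$. So $\cW$ and $\int_\tau^\infty\|\dot\omega\|^2$ decay exponentially. Therefore $\|\omega-\omega_\infty\|\le C\rho^{\beta_1}$ for some $\omega_\infty$ and some $\beta_1>0$.

\textbf{Step 3.} (\emph{The limit}). The function $\omega$ is bounded in $H^1(\nu)$. We pass to the limit in \eqref{eq:ss} and \eqref{eq:tr} along times at which $\|\dot\omega\|\to0$. It follows that $q=(-t)^{3/2}\omega_\infty(x/\sqrt{-t})$ vanishes on $L$, is supercaloric, and is a caloric cubic polynomial on each side of $L$. So $q$ has the stated form and the jump $J$ of $\partial_nq$ is non-positive, which gives $B\ge0$.

Let $d=(|x|^2-t)^{1/2}$ and $\psi=x_n+C_1x_n^{3/2}-d^{3/2}$. For $C_1$ large and $d_0$ small, $P\psi\le0$ in $\{x_n>0,\psi>0,d<d_0,t\le0\}$. By \eqref{eq:3-}, the closure of this set lies in $\Omega\cup\{0\}$. Comparison gives $\partial_tu\ge c\psi$ there. The same argument applies for $x_n<0$. Hence $\partial_tq\ge c|x_n|$ and $\alpha>0$.

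\textbf{Step 4.} (\emph{The uniform estimate}). Let $R=\vartheta\sqrt{\log(1/s)}$ with $\vartheta$ small. In $Q_{2R}$ the functions $(\pm(w_s-q)-s^{1/2})^+$ are subsolutions of the rescaled equation, up to errors $O(s^{1/2})$. For the upper sign this holds because $J\le0$ and because $w_s\le0$, $|q|\le s^{1/2}$ on $\Lambda$. For the lower sign it holds because $w_s\ge0=q$ on $L$. By Step 2 and \eqref{eq:lmp}, both functions are bounded by a positive power of $s$ on $B_R\times\{-1\}$. They are $O(s^{-\eps}R^3)$ in $Q_R$. The rescaled diffusion started in $B_1$ leaves $B_R$ within unit time with probability at most $Cs^{c\vartheta^2}$. We choose $\eps<c\vartheta^2/2$, and Dynkin's formula gives $\|w_s-q\|_1\le Cs^\beta$.
\end{proof}

The expansion produces a slab of stopping points between the two fronts. The barrier is of the kind used in \cite{FRS}.

\begin{lemma}\label{lem:slab}
Let $w_s\le q+\eps$ in $Q_2$, with $s\le\eps$ small. Then $u(x,t)=0$ whenever
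\[
|x'|\le s,\qquad-s^2\le t\le0,\qquad|J|\ge C\sqrt\eps\,s^2,\qquad|x_n+S|\le|J|/4.
\]
For fixed $s$, the same is true of every solution whose data and values are close enough to those of $u$.
\end{lemma}
\begin{proof}
Rescale by $s$. The point in question is $(y_0,t_0)$ and lies on $\{\xi=0\}$, where $\xi=y_n+s(S+\vartheta J)$ for some $|\vartheta|\le\frac14$. The hypothesis gives $u_{0,s}\le\frac12\xi^2+s(-\frac14|J||\xi|+C\xi^2+C\eps)$. Let
\[
\bar u=\tfrac12(1-C_1s)\xi^2+s\big(|y'-y_0'|^2+t_0-t\big),\qquad d=c_1|J(y_0',t_0)|,
\]
and consider the region $\{|y'-y_0'|\le d,\ |\xi|\le d,\ t_0-d^2\le t\le t_0\}$. There $\bar u\ge0$ and, for $C_1$ large, $P\bar u\ge-f+s$ for the rescaled data. If $c_1$ is small, then $\bar u-u_{0,s}\ge s(cd^2-C\eps)>0$ on the parabolic boundary. Comparison gives $u_{0,s}(y_0,t_0)\le\bar u(y_0,t_0)=0$. The inequalities have room to spare, so they persist under small perturbations.
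\end{proof}

Taking $\eps=Cs^\beta$ we find that, for some $s_1>0$,
\begin{equation}\label{eq:surf}
\{x_n=-S(x',t),\ -s_1^2\le t\le-|x'|^{2+\beta/3}\}\subset\Lambda.
\end{equation}
We also record that in $Q_s$ we have $|\nabla w|\le Cs^{3/2}$ by interpolation, $\partial_tu\le Cs$ by \eqref{eq:lmp}, and $|x_n|\le Cs^2$ on $\Lambda$ as in Step 1.

\section{Non-degenerate singular points}\label{sec:nd}

At a normalised singular point we put $\kappa=2$ if the rank is at least two and $\kappa=3$ if the rank is one. For $V\in\R^{n+1}$, $\partial_V$ is the derivative in the space-time direction $V$.

\begin{definition}\label{def:nd}
A function $h$ is \emph{negligible} if $\fint_{Q_s}|h-\pi|=O(s^{\kappa-1+\beta})$ for some $\beta>0$. Here $\pi=0$ if $\kappa=2$, and $\pi=x_nl(x)$ for some linear $l$ if $\kappa=3$. A point of rank at least two is \emph{non-degenerate} if $\partial_Vu$ is negligible only for $V=0$. A point of rank one is \emph{non-degenerate} if $B$ is positive definite.
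\end{definition}

At every degenerate point, $\partial_Vu$ is negligible for some $V\ne0$. To see this in rank one, note that $P(w-q)$ is a measure of total variation at most $Cs|Q_s|$ on $Q_s$. The energy inequality and Proposition \ref{prop:exp} give $\fint_{Q_s}|\nabla(w-q)|^2\le Cs^{4+\beta}$. If $B\xi'=0$, then $\partial_{\xi'}(p+q)$ has the form $x_nl(x)$. So $\partial_{\xi'}u$ is negligible.

\subsection{A three-scale estimate}
In the next lemma $a(0)=I$. The subspace $L$ has codimension at least two if $\kappa=2$, and $L=\{x_n=0\}$ if $\kappa=3$.

\begin{lemma}\label{lem:three}
For every $\eps\in(0,\frac12)$ there are $\eta,C>0$ with the following property. Let $s_0\le\eta$, let $h$ be bounded and continuous in $Q_{s_0}$, and assume for all $s\le s_0$ that:
\begin{itemize}
\item[(a)] $Ph^\pm\le\delta s^{\kappa-2}$ in $Q_s$, and $|Ph|\le\delta s^{\kappa-2}$ in $Q_s\cap\{\mathrm{dist}(x,L)>\eta s\}$;
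\item[(b)] if $\kappa=3$, each of $h^+$ and $h^-$ vanishes on a surface $\{x_n=-S(x',t)\}\cap Q_s\cap\{t\le-\eta s^2\}$, where $S$ is a parabolically homogeneous quadratic polynomial with coefficients bounded by $\eta/s_0$.
\end{itemize}
If $\|h\|_s=o(s^{\kappa-1+\eps})$, then $\|h\|_s\le C(s/s_0)^{\kappa-\eps}(\|h\|_{s_0}+\delta s_0^\kappa)$ for all $s\le s_0$.
\end{lemma}
\begin{proof}
We claim that there is a dimensional constant $C_0$ such that, for each $\theta\in(0,\frac14)$ and $\eta$ small enough,
\begin{equation}\label{eq:three}
\|h\|_{\theta s}\le C_0\theta^{1-\kappa}\|h\|_{\theta^2s}+C_0\theta^\kappa\big(\|h\|_s+\eta^{-1}\delta s^\kappa\big).
\end{equation}
Take a sequence of counterexamples with $\eta\to0$. Rescale so that $s=1$ and the last bracket equals $1$. A subsequence converges, locally uniformly off $L$ and in $L^1$, to a bounded function $\bar h$ which is caloric off $L$. If $\kappa=2$ then $L$ is polar, so $\bar h$ is caloric in $Q_1$. If $\kappa=3$, then (b) and the boundary estimate for subsolutions show that $\bar h$ vanishes continuously on $L$ for $t<0$. It then extends from each side by odd reflection.

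In both cases $\bar h$ is within $C\|Y\|^\kappa$ of a polynomial of parabolic degree at most $\kappa-1$, on each side of $L$ if $\kappa=3$. Hence $\|\bar h\|_{2\theta}\le C\theta^{1-\kappa}\|\bar h\|_{\theta^2}+C\theta^\kappa$. With \eqref{eq:lmp} this gives a contradiction for $C_0$ large, and \eqref{eq:three} follows.

Choose $\theta$ with $4C_0\theta^\eps\le1$. Put $N_j=\|h\|_{\theta^js_0}$ and $\Phi_j=A\theta^{j(\kappa-\eps)}+A'\theta^{j(\kappa-1+\eps)}$, where $A=C(N_0+\delta s_0^\kappa)$ with $C$ large and $A'>0$ is arbitrary. Then
\[
C_0\theta^{1-\kappa}\Phi_{j+1}+C_0\theta^\kappa\Phi_{j-1}\le\tfrac12\Phi_j.
\]
The ratio $N_j/\Phi_j$ tends to zero, so it attains its maximum. By \eqref{eq:three} the maximum is at most $1$. It remains to let $A'\to0$.
\end{proof}

Our first application turns negligibility into a closed condition.

\begin{lemma}\label{lem:U}
At each singular point there are $s_0,C>0$ such that the following holds for $s\le s_0$. Let $h=\partial_Vu+h_0$, where $h_0\in C(\overline{Q_s})$ vanishes on $\Lambda$ and $Ph_0=\psi(x)$ in $\Omega\cap Q_s$. Put
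\[
\mathsf N=\|h\|_s+s^2\big(|V|+\|\psi\|_s+s\|\nabla\psi\|_s\big).
\]
If $h$ is negligible, then $\|\pi\|_s\le C\mathsf N$ and $\|h-\pi\|_{\vartheta s}\le C\vartheta^{\kappa-1/2}\mathsf N$ for $\vartheta\le1$. If $\kappa=2$, the constants are uniform for nearby singular points of nearby solutions.
\end{lemma}
\begin{proof}
Let $\kappa=2$. The function $h$ is continuous, it vanishes on $\Lambda$, and $|Ph|\le C\mathsf Ns^{-2}$ in $\Omega$. So (a) holds for $s_0$ small, by Lemma \ref{lem:blow}. We use \eqref{eq:lmp} and Lemma \ref{lem:three} with some $\eps<\beta$ to improve the rate of decay. Then we apply Lemma \ref{lem:three} with $\eps=\frac14$, which gives constants independent of $h$.

Let $\kappa=3$. For $\xi\perp e_n$ we set
\[
M=\tfrac12\partial_Va(0)+e_n\otimes\xi-\xi\otimes e_n,\qquad k=\psi(0)-\partial_Vf(0),\qquad\tilde h=h+Mx\cdot\nabla u+ku.
\]
Then $\tilde h$ vanishes on $\Lambda$. Differentiating \eqref{eq:obs} gives $|P\tilde h|\le C(\mathsf Ns^{-3}+|\xi|)\|Y\|$ in $\Omega$. Moreover
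\begin{equation}\label{eq:rot}
Mx\cdot\nabla u+ku=x_n(Mx)_n+\tfrac k2x_n^2+O\big((|M|+|k|)\|Y\|^{5/2}\big).
\end{equation}
Choose $\xi$ so that $\pi+x_n(Mx)_n+\frac k2x_n^2$ is a multiple of $x_n^2$. That multiple is zero, because $P\tilde h\to0$ at the origin. Condition (b) holds by \eqref{eq:surf}. Arguing as for $\kappa=2$ we obtain $\|\tilde h\|_{\vartheta s}\le C\vartheta^{11/4}(\mathsf N+|\xi|s^2)$. On the other hand \eqref{eq:rot} gives $\|\tilde h\|_{\vartheta s}\ge c|\xi|\vartheta^2s^2-C\mathsf N$. A fixed small $\vartheta$ yields $|\xi|s^2\le C\mathsf N$, and the claim follows from \eqref{eq:rot}.
\end{proof}

The second application concerns a family $u^\lambda$, $\lambda\in\R^N$. Let $E_0$ be the set of pairs $(Z,\lambda)$ such that $Z$ is a singular point of $u^\lambda$ of rank at least two. For $i\ge1$, let $E_i$ be the set of pairs of rank one for which, in normalised coordinates,
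\begin{itemize}
\item $|u-\frac12x_n^2|\le i\|Y\|^3$ in $Q_{1/i}$, and the coefficients of $S$ are bounded by $i$;
\item \eqref{eq:surf} holds with $s_1$ and $\beta/3$ replaced by $1/i$.
\end{itemize}
By Section \ref{sec:one}, every singular pair belongs to some $E_i$.

\begin{lemma}\label{lem:sec}
Let $(Z_j,\lambda_j)\to(Z,\lambda)$ within one set $E_i$. Assume that $\delta_j=|(Z_j-Z,\lambda_j-\lambda)|>0$ and $(Z_j-Z,\lambda_j-\lambda)/\delta_j\to(V,\mu)$. If $\lambda$ is as in Lemma \ref{lem:diff}, or if $\lambda_j\equiv\lambda$, then $\partial_Vu^\lambda+h_\mu$ is negligible at $Z$.
\end{lemma}
\begin{proof}
Normalise at $Z$, and write $u=u^\lambda$. Suppose first that $i=0$ and let $h_j=u^{\lambda_j}(Z_j+\cdot)-u$. Then $\|h_j\|_{s_0}\le C\delta_j$ and $\|h_j\|_s=O(s^2)$. Where $h_j>0$ the first solution is positive, and where $h_j<0$ the second one is. Hence $Ph_j^\pm\le C\delta_j$, and $|Ph_j|\le C\delta_j$ where both solutions are positive. By Lemma \ref{lem:blow}, condition (a) holds with $s_0$ independent of $j$. So $\|h_j\|_s\le C\delta_js^{7/4}$. Since $h_j/\delta_j\to\partial_Vu+h_\mu$ in $\Omega$, the claim follows.

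Now let $i\ge1$. The blow-up at $Z_j$ vanishes on a hyperplane with unit normal $\nu_j\to e_n$. Put $\hat\delta_j=\delta_j+|\nu_j-e_n|$. We normalise $u^{\lambda_j}$ at $Z_j$ so that its blow-up is $\frac12x_n^2$, using a matrix within $C\hat\delta_j$ of the identity and a factor within $C\delta_j$ of $1$. Let $h_j$ be the difference between the resulting function and $u$. The two equations have the same $a(0)$ and $f(0)$, so (a) holds with $\delta=C\hat\delta_j$. Also $h_j^+$ vanishes on the surface \eqref{eq:surf} of the first solution, $h_j^-$ vanishes on that of the second one, and $\|h_j\|_s=O(s^3)$. Hence $\|h_j\|_s\le C\hat\delta_js^{11/4}$.

Along a subsequence $\delta_j/\hat\delta_j\to\vartheta$, and in the limit
\[
\vartheta(\partial_Vu+h_\mu)+Mx\cdot\nabla u+ku=O(\|Y\|^{11/4})
\]
for some $M$ and $k$. If $\vartheta=0$, then $k=0$ and $M$ is antisymmetric with $Me_n\ne0$, which contradicts \eqref{eq:rot}. So $\vartheta>0$, and \eqref{eq:rot} gives the claim.
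\end{proof}

\subsection{Isolation and stability}

\begin{proposition}\label{prop:iso}
A non-degenerate singular point $Z$ of $u^\phi$ is isolated in $\Sigma$. If $\phi_j\to\phi$ and $Z_j\to Z$ are singular points of $u^{\phi_j}$, then $Z_j$ is non-degenerate for large $j$.
\end{proposition}
\begin{proof}
\textbf{Step 1.} (\emph{Rank at least two}). Nearby singular points have rank at least two by Lemma \ref{lem:blow}. Isolation follows from Lemma \ref{lem:sec} with $\lambda_j\equiv\lambda$. If $\partial_{V_j}u^{\phi_j}$ is negligible at $Z_j$ with $|V_j|=1$, the uniform bound in Lemma \ref{lem:U} passes to the limit. Then $Z$ would be degenerate.

\textbf{Step 2.} (\emph{After a collision}). Let $u_j$ be solutions with convergent data, each with a normalised rank one point at the origin. Assume that $|u_j-p_j-q_j|\le C\|Y\|^{3+\beta}$ in a fixed cylinder $Q_s$, and that $q_j\to q$, where $q$ is as in Proposition \ref{prop:exp} with $B>0$. We show that there is no sequence of singular points $Y_j\ne0$ of $u_j$, at non-negative times, with $\rho_j=\|Y_j\|\to0$.

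Suppose that there is one. By \eqref{eq:w} and comparison with $C(|x|^2+Ct)^{3/2}$, the bound $|u_j-p_j|\le C\|Y\|^3$ holds at positive times too. Let $w_j=\rho_j^{-3}(u_j-p_j)(\rho_jx,\rho_j^2t)$. Then $\nabla w_j$ is locally bounded in $L^2$, and $\partial_tw_j\ge0$ is locally bounded by \eqref{eq:lmp}. A subsequence converges to a function $\bar q$ on $\R^{n+1}$ which equals $q$ for $t\le0$. The convergence is smooth off $L$, and the gradients converge in $L^1_{loc}$.

The source term $\rho_j^{-1}f\ind_\Lambda$ in the equation for $w_j$ is non-negative, has locally bounded mass and concentrates on $L$. On its support $w_j\le0$, while $w_j\ge0$ on $L$. So $\bar q$ solves the variational inequality for the heat equation with the Signorini constraint $\bar q\ge0$ on $L$. We use four properties of $\bar q$.
\begin{itemize}
\item Its spatial gradient is parabolically H\"older continuous up to $L$ from each side, with some exponent $\beta_2\in(0,1)$ (see \cite{DGPT}).
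\item It is parabolically homogeneous of degree $3$. Indeed its rescalings agree for $t\le0$, and the absolute difference of two solutions is subcaloric with polynomial growth.
\item Its odd part in $x_n$ is caloric, so it is the same polynomial for all times.
\item Its even part $q^e$ satisfies $\partial_tq^e\ge c|x_n|$, by comparison in each half-space.
\end{itemize}

Let the rescaled points $\hat Y_j$ converge to $\hat Y=((\xi',0),\hat t)$. Then $\|\hat Y\|=1$ and $\hat t\ge0$. Each $w_j$ is a supersolution up to a vanishing error and $w_j(\hat Y_j)\le0$, so $\bar q(\hat Y)=0$. Within parabolic distance $C\varrho$ of $\hat Y$, both $q^e$ and $(x-(\xi',0))\cdot\nabla q^e$ therefore equal $\frac12\hat J|x_n|+O(\varrho^{1+\beta_2})$, for a constant $\hat J\le0$. If $\hat t=0$, then $\hat J=-\xi'\cdot B\xi'<0$. Euler's identity now gives
\begin{equation}\label{eq:eul}
-\partial_{\xi'}q^e=2t\,\partial_tq^e-3q^e+(x-(\xi',0))\cdot\nabla q^e\ge c|x_n|-C\varrho^{1+\beta_2}.
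\end{equation}

Let $\varsigma=-\partial_{\xi'}S(\hat Y)$, $\xi_j=(\xi',\rho_j\varsigma)$ and $z_j=-\rho_j^{-2}(\partial_{\xi_j}u_j)(\rho_jx,\rho_j^2t)$. By the choice of $\varsigma$, the limit of $z_j$ is $-\partial_{\xi'}q^e+O(\varrho^2)$ near $\hat Y$. The function $z_j$ vanishes on the contact set, and $|Pz_j|\le C$ elsewhere for the rescaled operator. So \eqref{eq:eul} and \eqref{eq:lmp} give $z_j\ge-C\varrho^{1+\beta_2}$ in $Q_\varrho(\hat Y_j)$ for large $j$. We also have $z_j\ge c\varrho$ on the part of that cylinder where $x_n^2\ge c_0\varrho^2/2$, if $\varrho$ is small.

The rescaling $\hat u_j=(u_j)_{0,\rho_j}$ converges to $\frac12x_n^2$. Hence, for a small fixed $\varrho$, Lemma \ref{lem:pos} applies to $\varrho^{1-\beta_2/2}z_j-\hat u_j$ in $Q_\varrho(\hat Y_j)$. It gives $\partial_{\xi_j}u_j\le0$ in a backward cylinder at $Y_j$. All the estimates survive a small change of $(\xi',\varsigma)$. So the time section of $\{u_j=0\}$ contains an open cone with vertex $Y_j$, near its vertex. This is impossible at a singular point.

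\textbf{Step 3.} (\emph{Rank one}). Let $Z=0$ have rank one with $B>0$, so that $|J|\ge c\|(x',t)\|^2$ for $t\le0$. By Lemma \ref{lem:slab}, $\Lambda$ contains the slab $\{|x_n+S|\le|J|/4\}$ in a small cylinder $Q_{2s}$. The restrictions of $u$ to the two sides of the slab, extended by zero, solve \eqref{eq:obs}, and (F3) applies to them. So the origin is the only singular point near $Z$ with $t\le0$. Step 2 with $u_j=u$ excludes singular points with $t>0$, and $Z$ is isolated.

For the second claim let $u_j=u^{\phi_j}(Z_j+\cdot)$. By Lemma \ref{lem:slab} there are $s_j\to0$ such that $u_j$ vanishes on the same slab wherever $s_j\le\|(x',t)\|\le s$ and $t\le0$. Let $t_j\in[-s_j^2,0]$ be the supremum of the times $t\le0$ at which $\{u_j(\cdot,t)=0\}$ contains a continuous graph over $\{|x'|\le s\}$. Before time $t_j$ we can split $u_j$ into two solutions and apply (F3) to each. Thus, in $Q_{s/4}\cap\{t\le t_j\}$,
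\[
\{u_j=0\}=\{\gamma_j^-\le x_n\le\gamma_j^+\}.
\]
The two graphs, and $u_j$ on either side of them, have uniformly bounded derivatives of all orders.

If $\gamma_j^-<\gamma_j^+$ at time $t_j$, then all these boundary points are regular. In that case $t_j<0$, since the origin is singular, and the contact set still contains a graph at slightly later times. This contradicts the definition of $t_j$. So the two graphs touch at a point $Z_j^*$ of time $t_j$, and $Z_j^*\to0$ because of the slab.

The point $Z_j^*$ has rank one. Taylor's formula on each side gives its expansion $p_j+q_j$, with a remainder $O(\|Y\|^4)$ which is uniform in $j$. The two parts of $u_j$ converge with all derivatives to those of $u$, so $q_j\to q$. Hence $Z_j^*$ is non-degenerate for large $j$. The origin is a singular point of $u_j$ at a time not earlier than $t_j$. By Step 2 it coincides with $Z_j^*$ for large $j$.
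\end{proof}

\section{Generic data}\label{sec:gen}

The proof of Theorem \ref{thm:main} needs two more ingredients. The first one is a transversality property.

\begin{proposition}\label{prop:trans}
At every singular point, the functions $\partial_Vu+h_\phi$, with $V\in\R^{n+1}$ and $\phi\in\cF$, span a space of dimension at least $n+1$ modulo negligible functions.
\end{proposition}
\begin{proof}
We normalise at the point, and we write $h^s(x,t)=h(sx,s^2t)$. In each case we argue by contradiction, letting $s\to0$. Limits are identified as in the proof of Lemma \ref{lem:three}. By Lemma \ref{lem:U}, the limit $\bar h$ of bounded rescalings $h^s$ of negligible functions below satisfies
\begin{equation}\label{eq:lim}
\bar h=O(\|Y\|^{3/2})\ \text{ if }\kappa=2,\qquad\bar h=x_nl(x)+O(\|Y\|^{5/2})\ \text{ if }\kappa=3.
\end{equation}

\textbf{Step 1.} (\emph{Stopping problem, $\kappa=2$}). Take a unit vector $e\perp L$ and let $A_s=B_{s/4}(se/2)$. Start $\sqrt2W$ from a point of $A_\theta$, with $\theta\le\frac12$. With probability at least $2c_1$, independently of $\theta$, it stays in $B_1$ for a time $1-\theta^2$ and ends in $A_1$. It never meets $L$. So for fixed $\theta$ and small $s$, Dynkin's formula gives
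\[
\inf_{A_{\theta s}}\partial_tu(\cdot,-\theta^2s^2)\ge c_1\inf_{A_s}\partial_tu(\cdot,-s^2).
\]
Choosing $\theta\le c_1^4$ we get $\|\partial_tu\|_s\ge cs^{1/4}$. Hence there is a sequence $s\to0$ along which $\|\partial_tu\|_{Rs}\le R^{1/2}\|\partial_tu\|_s$ for $1\le R\le s_0/s$. Along a subsequence, $(\partial_tu)^s/\|\partial_tu\|_s$ converges to a constant by Liouville's theorem. The constant is positive by \eqref{eq:lmp}.

Let $\phi_\xi(x)=(\xi\cdot x)\zeta_1(x)$ for $\xi\in\R^n$. Suppose that, for each $s$ in our sequence, some
\[
h=\tau\,\partial_tu/\|\partial_tu\|_s+h_{\phi_\xi(\cdot/s)},\qquad|\tau|+|\xi|=1,
\]
is negligible. The expectation in the definition of $h_{\phi_\xi(\cdot/s)}$ is a solution in $\Omega$ bounded by $C|\xi|$, so its rescalings converge to a constant. Thus $\bar h=c'\tau+c''-\phi_\xi$, with $c'>0$ and $|c''|\le C|\xi|$. By \eqref{eq:lim} we get $\xi=0$ and then $\tau=0$, a contradiction.

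\textbf{Step 2.} (\emph{Stopping problem, $\kappa=3$}). For $\xi\in\R^{n-1}$ let $\phi_\xi=\sum_{i<n}\xi_i\chi_i$, where $\chi_i\ge0$ is a smooth bump concentrated near $e_i$ and positive there. Suppose that for all small $s$ some
\[
h=s^{-1}(\tau\,\partial_tu+\varsigma\,\partial_nu)+h_{\phi_\xi(\cdot/s)},\qquad|\tau|+|\varsigma|+|\xi|=1,
\]
is negligible. Then $\bar h=\tau\,\partial_tq+\varsigma x_n+\Pi-\phi_\xi$. Here $\Pi$ is a bounded ancient caloric function on each half-space with boundary values $\phi_\xi$, so it is their Poisson integral. Near the origin, the jump of $\partial_n\bar h$ across $L$ equals
\[
\tau\alpha+c_n\int\phi_\xi(y',0)|x'-y'|^{-n}\ud y',\qquad c_n>0.
\]
By \eqref{eq:lim} this function and its gradient vanish at $0$. If the bumps are concentrated enough, the second condition forces $\xi=0$. Then $\tau=0$, and \eqref{eq:lim} gives $\varsigma=0$. This is a contradiction.

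\textbf{Step 3.} (\emph{Stefan problem, interior sources}). For $\psi\in C_c^\infty(\Omega)$ let $\mathsf H\psi$ be the expected integral of $\psi$ along $(X_s,t-s)$, up to time $\tau_*\wedge\tau_\cD$. Consider the following $n+1$ functions, evaluated at $(x,-t)$:
\begin{gather*}
G\ \text{ and }\ \partial_iG\ \ (i\le n)\quad\text{if }\kappa=2,\\
\ind_{\{\pm x_n>0\}}\partial_nG\ \text{ and }\ \mathrm{sgn}(x_n)\partial_i\partial_nG\ \ (i<n)\quad\text{if }\kappa=3.
\end{gather*}
They are linearly independent. So we can choose an $(n+1)$-dimensional space $\Psi$ of test functions, supported in $\{t<0,\ x\notin L\}$, which is in duality with them.

Put $\psi_s=s^{-2}\psi(x/s,t/s^2)$. The rescalings of $\mathsf H\psi_s$ converge to the heat potential of $\psi$, taken in $\R^n$ if $\kappa=2$ and in the two half-spaces if $\kappa=3$. If that potential satisfies \eqref{eq:lim}, then $\psi$ is orthogonal to all the functions in the list. Hence, for a small $s$ which we now fix, $\mathsf H\psi_s$ is not negligible for any non-zero $\psi\in\Psi$.

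\textbf{Step 4.} (\emph{Stefan problem, boundary data}). Take $\varrho$ so small that all the $\psi_s$ are supported in $\{t<-\varrho^2\}$. We claim that each $\mathsf H\psi_s$ is a limit in $L^2(Q_\varrho)$ of functions $h_\phi$. Let $\varphi\in L^2(Q_\varrho)$ be orthogonal to all the $h_\phi$. The formula $\mathsf k(\psi)=\int\varphi\,\mathsf H\psi$ defines a signed measure on $\Omega$, which we extend by zero outside $\cD$.

Let $\chi$ be smooth, with compact support disjoint from $\Lambda$ and lying between the initial time and $-\varrho^2$. By Dynkin's formula, $\chi=\mathsf H(P\chi)+h_\phi$ in $\cD$, with $\phi=\partial_t\chi|_{\partial\cD}$. Since $\chi=0$ on $Q_\varrho$, we get $\mathsf k(P\chi)=0$. So for $t<-\varrho^2$ the measure $\mathsf k$ solves the adjoint heat equation off $\Lambda$, and it is analytic in $x$ there.

Each set $\R^n\setminus\Lambda_t$ is connected. Indeed it contains $\R^n\setminus I$, and on any other component $u(\cdot,t)$ would be positive and subharmonic with zero boundary values. Therefore $\mathsf k=0$ for $t<-\varrho^2$. In particular $\int\varphi\,\mathsf H\psi_s=0$, which proves the claim.

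Consider the space of continuous functions on $Q_\varrho$ which vanish on $\Lambda$ and are caloric in $\Omega$, with the $L^2$ norm. By \eqref{eq:lmp} and Lemma \ref{lem:U}, the negligible ones form a closed subspace. So the span of the $h_\phi$ has the same dimension as its closure modulo that subspace. By Step 3 this dimension is at least $n+1$.
\end{proof}

The second ingredient is a Sard-type lemma which requires no smoothness.

\begin{lemma}\label{lem:sard}
Let $E\subset\R^{n+1}\times\R^N$. Assume that at each point of $E$ all limits of secant directions to $E$ lie in a subspace $\mathcal T$, which has dimension at most $N$ and contains a non-zero vector $(V,0)$. Then the projection of $E$ on $\R^N$ has measure zero.
\end{lemma}
\begin{proof}
By the cone criterion for rectifiability \cite[Lemma 15.13]{Ma}, $E$ is a countable union of subsets of Lipschitz graphs over $N$-planes. At almost every point of such a subset, the tangent plane of the graph is spanned by limits of secants to $E$. So it equals $\mathcal T$ and contains $(V,0)$. The Jacobian of the projection vanishes there, and the area formula applies.
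\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set $\Sigma\cap K$ is compact, and limits of singular points are singular when $\phi$ varies. So Proposition \ref{prop:iso} gives (i) and the openness of $\cG_K$.

Let us prove (iii). At any singular point, the pairs $(V,\phi)$ for which $\partial_Vu+h_\phi$ is negligible form a closed subspace of $\R^{n+1}\times\cF$, by Lemma \ref{lem:U}. Its codimension is at least $n+1$ by Proposition \ref{prop:trans}. Since the $\phi_j$ span a dense subspace, there is $N$ such that
\[
\mathcal T=\{(V,\mu)\in\R^{n+1}\times\R^N:\ \partial_Vu+h_\mu\text{ is negligible}\}
\]
has dimension at most $N$. In that case we call the point $N$-transversal.

Let $\mathcal B_N$ be the set of sequences $\lambda$ for which the solution has a degenerate $N$-transversal singular point in $K$. It is the projection of a Borel set, hence universally measurable. It suffices to show that each $\mathcal B_N$ is null. By Fubini's theorem we may freeze $\lambda_j$ for $j>N$, and we may then discard the null set of Lemma \ref{lem:diff}.

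Fix $i\ge0$ and let $E\subset E_i$ consist of the remaining pairs $(Z,\lambda)$ which are degenerate and $N$-transversal. By Lemma \ref{lem:sec}, the limits of secant directions at a point of $E$ lie in $\mathcal T$. By degeneracy, $\mathcal T$ contains a non-zero vector $(V,0)$. So $E$ projects to a null set by Lemma \ref{lem:sard}. Taking the union over $i$ proves (iii).

Density follows from (iii), applied to $\phi_0\in\cF_0$ and to arbitrarily small multiples of a sequence $(\phi_j)$. The last statement follows by exhausting $\cO\times(0,T)$ with compact sets.
\end{proof}

\section*{Appendix}

\subsection*{Proof of (F1)--(F3)}
For the heat operator these facts are in \cite{C77,KN,CPS} (see also \cite[Section 3]{FRS}). We recall the arguments to show that smooth coefficients make no difference.

The function $\partial_tu\ge0$ is a subsolution, being a limit of differences of solutions. So it is bounded, by \eqref{eq:lmp}. Each time section then solves $\cL u=(f+\partial_tu)\ind_\Omega$, with a right-hand side bounded above and below on $\Omega$. This gives non-degeneracy and quadratic growth away from $\Gamma$ \cite{C98}. Interior estimates then bound $D^2u$.

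A limit $U$ as in (F2) is a non-negative entire solution for the heat operator, with bounded $\partial_tU$ and $D^2U$ and with $U(0)=0$. Such solutions satisfy $\partial_tU\le0$ and $D^2U\ge0$ for $t\le0$ \cite{C77,CPS}. Since $\partial_tU\ge0$, the function $U$ is time-independent for $t\le0$, and by uniqueness for all $t$. If the convex set $\{U=0\}$ has empty interior, then $U\in\cP$. Otherwise the blow-up of $U$ is a half-space solution \cite{C98}. Applying \eqref{eq:lmp} to $\partial_tu$ along such sequences shows that $\partial_tu\to0$ uniformly at $\Gamma$. This proves (F1) and (F2).

In (F3), rescale so that $s=1$. In an interior cylinder, \eqref{eq:lmp} and interpolation give $\partial_tu+|\nabla u-(x_n)_+e_n|\le C\sqrt{\eps_0}$. Let $V=(\xi,\tau)$ with $|\xi|,|\tau|\le1$ and $\xi_n\ge\vartheta$. If $\eps_0$ is small in terms of $\vartheta$, then Lemma \ref{lem:pos} applies to $\vartheta^{-1}\partial_Vu-u$. So $\Gamma$ is a Lipschitz graph in space-time, and its Lipschitz constant tends to zero with $\eps_0$.

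Every limit in (F2) at points of this graph vanishes on an open cone, so it is a half-space solution \cite{C98}. The previous step therefore applies at all small scales, with a flatness which tends to zero uniformly. It follows that the normal to $\Gamma$, and $D^2u$ and $\partial_tu$ in $\overline\Omega$, have a uniform modulus of continuity.

The transformation $y=(x',\partial_nu)$, $\psi=x_ny_n-u$ of \cite{KN} now leads to a smooth, uniformly parabolic equation for $\psi$, with zero Dirichlet data on $\{y_n=0\}$. The derivatives $D^2\psi$ and $\partial_t\psi$ have a uniform modulus of continuity. The $W^{2,1}_p$ estimates for difference quotients and the Schauder estimates then bound all derivatives. \qed

\end{document}
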